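\documentclass[a4paper, reqno, english]{smfart}

\usepackage{amsfonts, amsthm, amsmath, amssymb}

\renewcommand\AA{\mathbb{A}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\FF{\mathbb{F}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fl{\mathfrak{l}}
\newcommand\ve{\varepsilon}
\renewcommand\d{\,\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand\phi{\varphi}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\N}{N}

\newtheorem{lemma}{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}
\numberwithin{equation}{section}

\begin{document}
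\title[Polarised rational surfaces of degree greater than four]{Manin's conjecture for polarised rational surfaces of degree greater than four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjecture of Batyrev and Manin is proved, with the expected leading constant, for every split rational surface over a number field and every ample class $L$ such that $a(L)(-K\cdot L)>4$. On a split cubic surface this accounts for $1009/1024$ of the ample cone.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Suppose that $X$ is a non-singular projective surface over a number field $k$, and that $X$ becomes rational over $\overline{k}$. An ample line bundle $L$ with an adelic metric gives rise to a height $H_L$, and so to a counting function
$$
N_{U,L}(B):=\#\{x\in U(k): H_L(x)\leq B\}
$$
for each Zariski open subset $U\subseteq X$. Let $a(L)$ be the least real number $a$ for which $K_X+aL$ is pseudo-effective. Let $b(L)$ be the codimension of the smallest face of the pseudo-effective cone that contains $K_X+a(L)L$. Batyrev and Manin \cite{BM} conjecture that
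\begin{equation}\label{manin}
N_{U,L}(B)=c_{U,L}B^{a(L)}(\log B)^{b(L)-1}\big(1+o(1)\big)
\end{equation}
as $B\to\infty$, provided that $k$ is large enough and $U$ is small enough. The constant $c_{U,L}$ has been described by Peyre \cite{P} when $L=-K_X$, and by Batyrev and Tschinkel \cite{BT2} in general. We call $X$ \emph{split} if $X(k)\neq\emptyset$ and the Galois group acts trivially on $\Pic X_{\overline{k}}$. Any $X$ is split over all sufficiently large number fields.

For the anticanonical height on a del Pezzo surface, the difficulty of the problem is governed by the degree $K_X^2$. We extend this notion to arbitrary polarisations by setting
$$
d(L):=a(L)\,(-K_X\cdot L),
$$
which we call the \emph{degree} of $(X,L)$. It depends only on the ray through $L$. On a del Pezzo surface one has $d(L)\geq K_X^2$, with equality precisely when $L$ is proportional to $-K_X$.

Batyrev and Tschinkel \cite{BT1,BT2} have established \eqref{manin} for toric varieties, and Chambert-Loir and Tschinkel \cite{CLT} for compactifications of vector groups. For surfaces without a group action, most work has concerned the class $-K_X$. The split quintic del Pezzo surface was treated by de la Bret\`eche \cite{dp5} over $\QQ$ and by Bernert and Derenthal \cite{BD} over any number field. Bernert, Derenthal and Wilsch \cite{BDW} allow any metric. In degree $4$, de la Bret\`eche and Browning \cite{BB} have proved \eqref{manin} for one surface with a conic fibration. For general quartic del Pezzo surfaces with such a fibration there is Salberger's bound $O(B^{1+\ve})$, which was extended to number fields by Browning and Swarbrick Jones \cite{BSJ} and sharpened by Browning and Sofos \cite{BS}. For cubic surfaces with three coplanar rational lines there is Heath-Brown's bound $O(B^{4/3+\ve})$ in \cite{HB}.

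Less is known about other polarisations. Upper bounds in parts of the ample cone of a del Pezzo surface go back to Batyrev and Manin \cite{BM} and to Manin and Tschinkel \cite{MT}. The work closest to ours is that of Frei and Loughran \cite{FL}. They obtain \eqref{manin} on conic bundles when $L$ is the sum of $-K_X$ and a sufficiently large multiple of the fibre.

The following result places no restriction on the Picard rank of $X$, or on the position of the points that are blown up in its construction.

\begin{thm*}
Let $X$ be a split rational surface over a number field $k$, and let $L$ be an adelically metrised line bundle on $X$.
\begin{enumerate}
\item If $L$ is ample and $d(L)>4$, then \eqref{manin} holds for every sufficiently small dense open subset $U\subseteq X$, and $c_{U,L}>0$ is the constant predicted by Batyrev and Tschinkel.
\item If $L$ is nef and big, and $d(L)\geq 4$, then there is a dense open subset $U\subseteq X$ such that $N_{U,L}(B)\ll B^{a(L)+\ve}$ for every $\ve>0$.
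\end{enumerate}
\end{thm*}

For example, let $X$ be the blow-up of $\PP^2$ in any number of $k$-rational points, infinitely near ones included. Let $\Lambda$ be the class of a line and let $E_j$ be the total exceptional divisors. Then the first part applies to every ample class $e\Lambda-\sum m_jE_j$ with $3\max m_j\leq e$ and $3\sum m_j<5e$.

For del Pezzo surfaces one can say how much of the ample cone is covered. We measure a cone by the volume of its intersection with the hyperplane $-K_X\cdot L=1$.

\begin{cor*}
Let $X$ be a split del Pezzo surface. If $K_X^2=4$, then \eqref{manin} holds for every ample class that is not proportional to $-K_X$. If $K_X^2=3$, it holds for all $L$ in an explicit open cone, which makes up $1009/1024$ of the ample cone. For $K_X^2=2$ and $K_X^2=1$ the corresponding proportions exceed $0.77$ and $0.29$, respectively.
\end{cor*}

The theorem stops short of the anticanonical height on a cubic surface, where \eqref{manin} remains open. Nor does it give an asymptotic formula when $d(L)=4$.

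Let us describe the proof. In \S\ref{s:prelim} we contract curves until the adjoint class becomes nef. This leads either to a del Pezzo surface $Y$ of degree at least $5$, or to a conic bundle. We then show that when $d(L)\geq4$, the class $a(L)L$ dominates a convex combination of anticanonical classes of contractions $S$ of $X$ with $K_S^2\geq 4$. The idea of comparing a height with those on simpler contractions comes from \cite{BM,MT}. In our setting the surfaces $S$ need not have $-K_S$ nef, and their conic fibrations can have non-reduced fibres.

In \S\ref{s:fibres} we develop a way of counting points on the fibres that tolerates such degenerations. In \S\ref{s:four} we use it to prove the bound $O(B^{1+\ve})$ for all the surfaces $S$. Here we follow the strategy of Salberger, as described in \cite{BB}, in which each point is placed on a fibre of small height.

The loss of $B^\ve$ is harmless for points that lie very close, in the adelic sense, to the exceptional locus of $X\to Y$. For points at an intermediate distance we need an upper bound with the correct power of $\log B$, and this is the subject of \S\ref{s:range}. The remaining points are handled in \S\ref{s:main}, using known equidistribution theorems on $Y$. The corollary is deduced in \S\ref{s:dp}.

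\begin{notat}
The absolute values $|\cdot|_v$ are normalised so that the product formula holds. We write $q_v$ for the size of the residue field if $v$ is finite, and put $q_v:=2$ if $v\mid\infty$. On $k_v^2$, let $\|\cdot\|_v$ be the maximum norm if $v$ is finite, and the Euclidean norm raised to the power $[k_v:\RR]$ otherwise. On $\PP^1$ we use the height and the distances
$$
H(y):=\prod_v\|y\|_v,\qquad d_v(y,z):=\frac{|y_0z_1-y_1z_0|_v}{\|y\|_v\|z\|_v}\leq 1 .
$$
A \emph{disc} of radius $r$ is a set $\{y\in\PP^1(k_v): d_v(y,z)\leq r\}$, where $z\in\PP^1(k_v)$ and $r\leq1$ is a power of $q_v$. It has measure $\asymp r$ for the standard probability measure $\d y$.

A \emph{modulus} is a finite formal product $\fm=\prod_v v^{m_v}$ over all places, archimedean ones included, with $m_v\in\ZZ_{\geq0}$. We put
$$
\N\fm:=\prod_v q_v^{m_v},\qquad \tau(\fm):=\prod_v(1+m_v),\qquad \rad\fm:=\prod_{m_v>0}v .
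$$
There are $O(T)$ moduli of norm at most $T$, and $\tau(\fm)\ll(\N\fm)^\ve$. Rankin's trick gives
\begin{equation}\label{eq:rankin}
\sum_{\N\fm\leq T}\frac1{\N\rad\fm}\ll T^\ve,\qquad
\#\{\fm:\N\fm\leq T,\ \rad\fm\mid\fq\}\ll (T\N\fq)^\ve .
\end{equation}
For distinct $u,z\in\PP^1(k)$, let $\fm(u,z)$ be the modulus with exponents
$$
m_v(u,z):=\lfloor-\log d_v(u,z)/\log q_v\rfloor .
$$
By the product formula we have $\N\fm(u,z)\asymp H(u)H(z)$.

For classes $D,D'$ with real coefficients, $D\geq D'$ means that $D-D'$ is the class of an effective $\RR$-divisor. In that case $H_D\gg H_{D'}$ on a dense open subset. Pull-backs under birational morphisms are left out of the notation. Implied constants may depend on $k$, on the surfaces and metrics, and on $\ve>0$, which need not be the same at each occurrence.
\end{notat}

\section{Technical results}\label{s:tech}

\subsection{Counting rational points on the line}

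For $g\in\GL_2(k_v)$ and $y\in\PP^1(k_v)$, define
$$
\phi_g(y):=|\det g|_v\,\frac{\|y\|_v^2}{\|gy\|_v^2}.
$$
Given a disc of radius $r$, there exists $g$ such that
\begin{equation}\label{eq:disc}
\phi_g(y)\geq
\begin{cases}
1/r,&\mbox{if $v$ is finite,}\\
1/(4r),&\mbox{if $v\mid\infty$,}
\end{cases}
\end{equation}
throughout the disc. Indeed, after moving the centre to $[1,0]$ by an isometry, one takes $g=\mathrm{diag}(1,\lambda)$ with $|\lambda|_v=1/r$. Our first result is an adelic version of a familiar bound for primitive lattice points in an ellipse (compare \cite[Lemma 1]{BB}).

\begin{lemma}\label{lem:line}
Uniformly in $(g_v)\in\GL_2(\AA_k)$ and $Z>0$, we have
$$
\#\Big\{y\in\PP^1(k): H(y)^2\leq Z\prod_v\phi_{g_v}(y)\Big\}\ll 1+Z .
$$
In particular, $O(1+T^2\prod_v r_v)$ points of height at most $T$ lie in given discs of radii $r_v$, where $r_v=1$ for almost all $v$.
\end{lemma}

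\begin{proof}
We have $d_v(g_vy,g_vz)^2=d_v(y,z)^2\phi_{g_v}(y)\phi_{g_v}(z)$. Two distinct points $y,z$ of the set therefore satisfy
$$
\prod_{v\mid\infty}d_v(g_vy,g_vz)\geq\prod_v d_v(g_vy,g_vz)\geq Z^{-1},
$$
by the product formula. Hence the points $(g_vy)_{v\mid\infty}$ are at mutual distance $\gg Z^{-1/[k:\QQ]}$ in a fixed compact manifold of dimension $[k:\QQ]$. This proves the first statement, and the second follows from \eqref{eq:disc}.
\end{proof}

\subsection{A divisor sum}

Given a finite set $\Sigma\subset\PP^1(k)$ and a point $u\notin\Sigma$, put
$$
\fm(u):=\prod_{z\in\Sigma}\fm(u,z).
$$
The greatest common divisor of any two of these factors has bounded norm.

\begin{lemma}\label{lem:div}
Let $z_1,\dots,z_r\in\Sigma$ be distinct, with $0\leq r\leq3$, and let
$$
\kappa(u):=\prod_{i\leq r}\tau(\fm(u,z_i)).
$$
If $T\geq2$ and $\N\fn\ll T^{1/2}$, then
$$
\sum_{\substack{u\notin\Sigma,\ H(u)\leq T\\ \fn\mid\fm(u)}}\kappa(u)\ll \frac{T^2(\log T)^r}{(\N\fn)^{1-\ve}}.
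$$
\end{lemma}

\begin{proof}
For each $u$ in the sum we can write $\fn=\prod_{z\in\Sigma}\fn_z$ with $\fn_z\mid\fm(u,z)$. There are $O((\N\fn)^\ve)$ factorisations of $\fn$ to consider. Moreover, $\tau(\fm(u,z_i))$ is at most twice the number of divisors $\fd_i\mid\fm(u,z_i)$ with $\N\fd_i\ll T^{1/2}$.

Let $\fl_z$ be the least common multiple $[\fn_z,\fd_i]$ if $z=z_i$, and let $\fl_z=\fn_z$ otherwise. The conditions $\fl_z\mid\fm(u,z)$ confine $u$ to discs whose radii have product $O(1/\prod_z\N\fl_z)$. By Lemma \ref{lem:line} they are met by $O(1+T^2/\prod_z\N\fl_z)$ points. On summing over the $\fd_i$, the first term contributes $O(T^{3/2})$, which is acceptable. For the second we use
$$
\sum_{\N\fd\ll T}\frac1{\N[\fn_z,\fd]}\ll\frac{\tau(\fn_z)\log T}{\N\fn_z},
$$
and the lemma follows.
\end{proof}

\subsection{Rulings}

By a \emph{ruling} of a rational surface $S$ we mean a morphism $f:S\to\PP^1$ whose general fibre $F$ is a non-singular rational curve. Thus $F^2=0$ and $-K_S\cdot F=2$.

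Assume that $S$ is split. Every divisor class then comes from a line bundle over $k$, so all rulings are defined over $k$. A curve of negative self-intersection is the only effective divisor in its class, so it too is defined over $k$. Hence contractions of $S$ are split, and singular fibres lie above $k$-points. There is a class of degree $1$ on the fibres. Contracting $(-1)$-curves in the fibres therefore leads to a Hirzebruch surface $\FF_e$. It follows that the support of each fibre has normal crossings, and that each non-reduced fibre accounts for at least two of the $8-K_S^2$ contractions.

\begin{lemma}\label{lem:two}
Let $S\not\cong\PP^2$ be a split rational surface with $K_S^2\geq4$. Then there are rulings, possibly equal, whose fibres satisfy $-K_S\geq F+F'$.
\end{lemma}

\begin{proof}
We may work over $\overline k$. Let $F$ be the fibre of any ruling. The class $2K_S+F$ has negative degree on $F$, so it is not effective. The Riemann--Roch theorem now gives
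$$
h^0(-K_S-F)\geq K_S^2-2\geq2 .
$$
Hence there is an irreducible curve $C$ with $C^2\geq0$ such that $-K_S-F-C$ is effective. In particular $K_S+C$ is not effective. Since $H^1(S,K_S)=0$, the adjunction sequence shows that $C$ has arithmetic genus $0$.

If $C^2=0$ we take $F'=C$. Otherwise $|C|$ defines a birational morphism onto a surface of degree $C^2$ in $\PP^{C^2+1}$. By the classification of surfaces of minimal degree, $C$ is the pull-back of a non-zero nef class on $\PP^2$ or on some $\FF_e$. A birational morphism $S\to\PP^2$ factors through $\FF_1$, so we may assume the latter. Finally, every non-zero integral nef class on $\FF_e$ dominates the fibre of a ruling.
\end{proof}

\section{Preliminary manipulations}\label{s:prelim}

Let $L$ be nef and big on the split rational surface $X$, and put $M:=a(L)L$.

\begin{lemma}\label{lem:mmp}
There is a composite $X\to Y$ of blow-ups of $k$-points, with total exceptional divisors $E_1,\dots,E_n$, such that
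\begin{equation}\label{eq:M}
M=-K_X+\sum_{j}\nu_jE_j+cF,\qquad 0<\nu_j\leq1 ,
\end{equation}
and one of the following holds:
\begin{enumerate}
\item[(i)] $c=0$;
\item[(ii)] $c>0$ and $F$ is the fibre of a ruling of $Y$.
\end{enumerate}
We have
\begin{equation}\label{eq:d}
d(L)=K_X^2+\sum_j\nu_j+2c .
\end{equation}
Assume further that $L$ is ample. Then $\nu_j<1$ for all $j$. In case \textup{(i)}, $Y$ is a del Pezzo surface with $K_Y^2\geq d(L)$, and $b(L)=\rank\Pic Y$. In case \textup{(ii)} we have $b(L)=1$.
\end{lemma}

\begin{proof}
The class $K_X+M$ is pseudo-effective but not big. If it is not nef, there is an irreducible curve $C$ with $(K_X+M)\cdot C<0$. Then $C^2<0$ and $K_X\cdot C<0$, so $C$ is a $(-1)$-curve. Contract it to obtain $X'$, and let $M'$ be the push-forward of $M$. We have
$$
K_X+M=K_{X'}+M'+\nu C,\qquad \nu=1-M\cdot C\in(0,1].
$$
The class $M'$ is nef and big, and it is ample if $M$ is. The class $K_{X'}+M'$ is pseudo-effective but not big.

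Repeating this step, we reach a surface $Y$ on which $K_Y+M_Y$ is nef. It is semiample by the base point free theorem, and it is not big. So it is either zero or a positive multiple of the fibre $F$ of a fibration over $\PP^1$. In the second case $K_Y\cdot F=-M_Y\cdot F<0$, so the fibration is a ruling. This proves \eqref{eq:M}, and \eqref{eq:d} follows on intersecting with $-K_X$.

Now let $L$ be ample. In case (i) the class $-K_Y=M_Y$ is ample, and $K_Y^2=K_X^2+n\geq d(L)$. The smallest face containing $K_X+M$ is generated by the exceptional curves in case (i), and by all components of fibres in case (ii). This gives the value of $b(L)$.
\end{proof}

The next result explains the role of the number $4$.

\begin{lemma}\label{lem:convex}
Let $M$ be any class of the shape \eqref{eq:M}, where we now allow $0\leq\nu_j\leq1$ and $c\geq0$. Suppose that
$$
K_X^2+\sum_j\nu_j+2c\geq4 .
$$
Then there are finitely many birational morphisms $X\to S_i$ onto non-singular surfaces with $K_{S_i}^2\geq4$, and numbers $\lambda_i>0$ with sum $1$, such that
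$$
M\geq\sum_i\lambda_i(-K_{S_i}).
$$
If $c=0$, the morphism $X\to Y$ factors through every $S_i$. If $c>0$, the ruling with fibre $F$ factors through every $S_i$.
\end{lemma}

\begin{proof}
The point $(\nu_1,\dots,\nu_n,2c)$ lies in the polytope cut out of $[0,1]^n\times[0,\lceil 2c\rceil]$ by the condition that the coordinates sum to at least $4-K_X^2$. At a vertex, either all the coordinates are endpoints of their intervals, or all but one are and the sum equals $4-K_X^2$. So the vertices are integral. By convexity we may assume that $\nu_j\in\{0,1\}$ and $2c\in\ZZ$.

Let $J=\{j:\nu_j=1\}$. Suppose that $j\in J$ and $j'\notin J$, and that the $j'$th centre is infinitely near to the $j$th. Then $E_j\geq E_{j'}$, so replacing $j$ by $j'$ can only decrease $M$. After finitely many such replacements, the blow-ups with indices outside $J$ can all be performed first. This gives a factorisation $X\to S\to Y$ with
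$$
M\geq-K_S+cF,\qquad K_S^2+2c\geq4 .
$$

We finish by induction on $2c$. If $K_S^2\geq4$, as happens when $c=0$, there is nothing more to prove. Otherwise the ruling of $S$ has a singular fibre. Each of its components $C$ satisfies $-K_S\cdot C=2+C^2\leq1$, with equality only for $(-1)$-curves. Since $-K_S\cdot F=2$, the fibre contains $(-1)$-curves $C_1,C_2$, possibly equal, with $F\geq C_1+C_2$. Let $S_i$ be the contraction of $C_i$. Then $K_{S_i}^2=K_S^2+1$ and
$$
-K_S+cF\geq\frac12\sum_{i=1,2}\Big(-K_{S_i}+\big(c-\tfrac12\big)F\Big).
$$
The induction hypothesis applies to both summands.
\end{proof}

\section{Parametrisation of the fibres}\label{s:fibres}

Let $f:S\to\PP^1$ be a ruling of a split rational surface. Choose a non-empty finite set $\Sigma\subset\PP^1(k)$ containing the images of the singular fibres, together with a trivialisation
$$
f^{-1}(\PP^1\setminus\Sigma)\cong(\PP^1\setminus\Sigma)\times\PP^1 .
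$$
We write $(u,y)$ for the coordinates. Given an adelic metric on $-K_S$, let $\Phi_v(u,y)$ be its ratio to the standard anticanonical metric on $\PP^1\times\PP^1$. Then
\begin{equation}\label{eq:Phi}
H_{-K_S}(u,y)=\frac{H(u)^2H(y)^2}{\prod_v\Phi_v(u,y)} .
\end{equation}
Up to a factor $\asymp1$, the measure $\Phi_v\d u\d y$ is the one that the metric induces on $S(k_v)$. In order to apply Lemma \ref{lem:line}, we shall majorise $\Phi_v(u,\cdot)$ by a few functions $\phi_g$.

For $u\in\PP^1(k)\setminus\Sigma$, let $m_v$ be the exponent of $v$ in $\fm(u)$. Let $m_v'\leq m_v$ be the sum of the $m_v(u,z)$ over those $z\in\Sigma$ whose fibre is non-reduced. We fix a sufficiently large finite set $V_0$ of places, containing the archimedean ones.

\begin{lemma}\label{lem:local}
If $v\notin V_0$ and $m_v=0$, then $\Phi_v(u,\cdot)=1$. For any $v$ there is a set $\mathcal{G}\subset\GL_2(k_v)$, with $O(1+m_v)$ elements, such that
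$$
\Phi_v(u,y)\ll(1+m_v)\,q_v^{\max\{m_v'-1,0\}}\max_{g\in\mathcal G}\phi_g(y)
$$
for all $y\in\PP^1(k_v)$. The implied constants are independent of $u$ and $v$.
\end{lemma}

\begin{proof}
The choice of metric is immaterial. Write $-K_S$ as a difference of two very ample classes, and metrise each by a basis of sections. In this way we may assume that
$$
\Phi_v(u,y)=\frac{\max_j|Q_j(u,y)|_v}{\max_i|P_i(u,y)|_v}.
$$
Here the $P_i$ and $Q_j$ are bihomogeneous forms with integral coefficients, evaluated at vectors of norm $1$. Neither family has a common zero with $u\notin\Sigma$. By the Nullstellensatz, both maxima are $\gg q_v^{-Cm_v}$ for some constant $C$, and the implied constant is $1$ when $v\notin V_0$. This proves the first assertion. It also shows that $\Phi_v(u,\cdot)$ varies by at most a bounded factor on any disc of radius
$$
r_0:=q_v^{-C'(1+m_v)},
$$
for a suitable integer $C'$.

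We claim that
\begin{equation}\label{eq:sigma}
\sigma:=\int_{\PP^1(k_v)}\Phi_v(u,y)\d y\ll(1+m_v)\,q_v^{\max\{m_v'-1,0\}}.
\end{equation}
Up to a bounded factor, $\sigma$ is the volume of the fibre $f^{-1}(u)$ for the Leray form. The claim is clear when $m_v=0$, and also when $v\in V_0$ and $m_v$ is bounded. Otherwise $u$ is close to a single point $z\in\Sigma$. Let $t$ be a local parameter at $z$, so that $|t(u)|_v\asymp q_v^{-m_v}$.

Suppose first that $v\notin V_0$. The support of $f^{-1}(z)$ has normal crossings modulo $v$, and its multiplicities are $v$-adic units. Each residue class of $S(k_v)$ meeting $f^{-1}(u)$ therefore has coordinates $\xi,\eta$, running over the maximal ideal, in which the measure is $\d\xi\d\eta$ and
$$
t=\gamma\xi^\alpha\eta^\beta .
$$
Here $\gamma$ is a constant unit, and $\alpha\geq1$ and $\beta\geq0$ are bounded. The Leray measure is $|\xi/t|_v\d\eta$, and each $\eta$ corresponds to at most $\alpha$ values of $\xi$.

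There are $O(q_v)$ classes with $\beta=0$. In each of these $|\xi|_v$ is constant on the fibre, and the contribution is $O(q_v^{-1}|\xi/t|_v)$. There are $O(1)$ classes with $\beta>0$. In these $|\eta|_v$ takes at most $m_v$ values, each of which contributes $O(|\xi\eta/t|_v)$. The ratios $|\xi/t|_v$ and $|\xi\eta/t|_v$ that occur here are equal to $1$ if $f^{-1}(z)$ is reduced, and they are always at most $q_v^{m_v-1}$. This gives \eqref{eq:sigma}. For $v\in V_0$ the same computation applies in a fixed finite set of charts, with $|\eta|_v$ placed in dyadic ranges if $v\mid\infty$.

Now let $\mathcal Z\subset\PP^1(\overline{k_v})$ be the set of zeros of those forms $P_i(u,\cdot)$ and $Q_j(u,\cdot)$ that do not vanish identically. It is non-empty and has $O(1)$ elements. The absolute value of each such form at $y$ is a constant multiple of a product of distances $d_v(y,\zeta)$, with $\zeta\in\mathcal Z$. Given $y$, let $r=r(y)$ be the largest power of $q_v$ not exceeding $\max\{r_0,d_v(y,\mathcal Z)\}$.

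We assert that $\Phi_v(u,y')\gg\Phi_v(u,y)$ for all $y'$ in a set of measure $\gg r$. If $r=r_0$ we have seen this already. Suppose that $r>r_0$, so that $r\leq d_v(y,\mathcal Z)$. If $v\mid\infty$ we take the disc of radius $r/4$ about $y$. If $v$ is finite, we split the disc of radius $r$ about $y$ into $q_v$ or $q_v+1$ discs of radius $r/q_v$. On these we have $d_v(y',\zeta)=d_v(y,\zeta)$ unless $d_v(y',\zeta)<r$. This excludes at most $\#\mathcal Z$ of the smaller discs, and it does not exclude the one containing $y$. The assertion follows.

We conclude that $\Phi_v(u,y)\ll\sigma/r(y)$. The function $r(y)$ takes $O(1+m_v)$ values. The points with $r(y)=r$ satisfy $d_v(y,\mathcal Z)<q_vr$, so they are covered by $O(1)$ discs of radius $r$. It remains to apply \eqref{eq:disc} and \eqref{eq:sigma}.
\end{proof}

On del Pezzo surfaces we need a version that loses nothing at almost all places.

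\begin{lemma}\label{lem:local'}
Suppose that $S$ is a split del Pezzo surface, and that the singular fibres of $f$ lie above $z_1,\dots,z_r$. Then there is a set $\mathcal G\subset\GL_2(k_v)$, with at most $\prod_i(1+m_v(u,z_i))$ elements, such that
$$
\Phi_v(u,y)\leq C_v\max_{g\in\mathcal G}\phi_g(y).
$$
Here $C_v$ is independent of $u$ and $y$, and $C_v=1$ for $v\notin V_0$.
\end{lemma}

\begin{proof}
If $r=0$ then $S$ is the projectivisation of a vector bundle. For the metric induced by an adelic norm on this bundle, $\Phi_v(u,\cdot)$ is itself of the form $\phi_g$.

If $r\geq1$ we can contract one line in each singular fibre so as to obtain $\PP^1\times\PP^1$. A change of trivialisation only replaces each $\phi_g$ by another function of the same kind, so we may use these coordinates. If the points blown up are $(z_i,w_i)$, we can take
$$
\Phi_v(u,y)=\prod_{i\leq r}\max\{d_v(u,z_i),d_v(y,w_i)\}^{-1}.
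$$
All but at most one of the factors are bounded, and for $v\notin V_0$ all but at most one are equal to $1$. If the $i$th factor lies in $[q_v^j,q_v^{j+1})$, then $j\leq m_v(u,z_i)$ and $y$ lies in the disc of radius $q_v^{-j}$ about $w_i$. There are at most $1+\sum_i m_v(u,z_i)$ such discs, and \eqref{eq:disc} completes the proof.
\end{proof}

\section{Surfaces with $K^2\geq4$}\label{s:four}

Throughout this section $S$ is a split rational surface with $K_S^2\geq4$.

\begin{lemma}\label{lem:fibres}
Let $f$ be a ruling of $S$. There is a dense open subset $U\subseteq S$ such that
$$
\#\{x\in U(k):H(f(x))\leq T,\ H_{-K_S}(x)\leq Z\}\ll T^\ve(T^2+Z)
$$
for all $T\geq1$ and $Z>0$.
\end{lemma}

\begin{proof}
Since $8-K_S^2\leq4$, at most two fibres are non-reduced. Enlarging $\Sigma$ if necessary, we may choose distinct $z_1,z_2\in\Sigma$ so that all other fibres are reduced. Let $U=f^{-1}(\PP^1\setminus\Sigma)$. Fix $u\notin\Sigma$ with $H(u)\leq T$, and put $\fm_i=\fm(u,z_i)$, so that $\N\fm_i\asymp H(u)$.

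Apply Lemma \ref{lem:local} at the places that divide $\fm(u)$ or belong to $V_0$. The products of the implied constants, and of the numbers $1+m_v$, are $O(T^\ve)$. We obtain $O(T^\ve)$ elements $(g_v)\in\GL_2(\AA_k)$ such that
$$
\prod_v\Phi_v(u,y)\ll\frac{T^\ve H(u)^2}{\N\rad\fm_1\,\N\rad\fm_2}\max_{(g_v)}\prod_v\phi_{g_v}(y).
$$
By \eqref{eq:Phi} and Lemma \ref{lem:line}, the fibre above $u$ contributes
$$
\ll T^\ve\Big(1+\frac{Z}{\N\rad\fm_1\,\N\rad\fm_2}\Big).
$$
The first term sums to $O(T^{2+\ve})$. For given $\fm_1,\fm_2$ we have $H(u)^2\ll\N(\fm_1\fm_2)$, and $u$ lies in discs whose radii have product $O(1/\N(\fm_1\fm_2))$. Lemma \ref{lem:line} shows that there are $O(1)$ such $u$. Thus the second term sums to $O(T^\ve Z)$, by \eqref{eq:rankin}.
\end{proof}

\begin{lemma}\label{lem:linear}
There is a dense open subset $U\subseteq S$ such that $N_{U,-K_S}(Z)\ll Z^{1+\ve}$ for all $Z>0$.
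\end{lemma}

\begin{proof}
For $\PP^2$ this follows from Schanuel's theorem. Otherwise Lemma \ref{lem:two} provides rulings $f,f'$ such that
$$
H(f(x))H(f'(x))\ll H_{-K_S}(x)
$$
on a dense open subset. In particular we may assume that $Z\gg1$. One of the two factors on the left is $O(Z^{1/2})$, and we apply Lemma \ref{lem:fibres} to each ruling.
\end{proof}

We can now prove the second part of the theorem. If $d(L)\geq4$, Lemmas \ref{lem:mmp} and \ref{lem:convex} give
$$
H_L(x)^{a(L)}\gg\prod_iH_{-K_{S_i}}(x)^{\lambda_i}\geq\min_iH_{-K_{S_i}}(x)
$$
on a dense open subset. The bound $N_{U,L}(B)\ll B^{a(L)+\ve}$ follows from Lemma \ref{lem:linear}.

\section{Reducing the range of summation}\label{s:range}

From now on $L$ is ample and $d(L)>4$. We write $a=a(L)$, $b=b(L)$ and $H_M:=H_L^a$. The dense open subset $U$ will be shrunk finitely many times without comment. In this section we assume that we are in case (i) of Lemma \ref{lem:mmp}, so that $Y$ is a split del Pezzo surface of degree at least $5$.

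Fix an anticanonical height $H_Y$ on $Y$. For each $j$, choose multiplicative local heights $G_{j,v}\geq1$ for the effective divisor $E_j$, whose values are powers of $q_v$ when $v$ is finite. Put
$$
G_v:=\prod_jG_{j,v},\qquad G:=\prod_vG_v .
$$
Since $-K_X=-K_Y-\sum E_j$, we may take $H_{-K_X}=H_Y/G$. For any ruling of $Y$, the functions in \eqref{eq:Phi} attached to $X$ and $Y$ are then related by $\Phi_v^X=G_v\Phi_v^Y$.

Our aim is to show that few points have $G(x)$ large. We begin with a bound for the anticanonical counting function of $X$ itself, restricted to points where $G$ is small. It makes no reference to $L$, and holds for any birational morphism from $X$ to a split del Pezzo surface $Y$ of degree at least $5$.

\begin{lemma}\label{lem:logfree}
Let $f$ be a ruling of $Y$ with $r$ singular fibres. Let $T\geq2$, $Z>0$ and $1\leq R\leq T^{1/9}$. Then
$$
\#\left\{x\in U(k):
\begin{array}{l}
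T/2<H(f(x))\leq T,\\
G(x)\leq R,\ H_{-K_X}(x)\leq Z
\end{array}\right\}
\ll R^\ve Z(\log T)^r+RT^{2+\ve}.
$$
\end{lemma}

\begin{proof}
We have $r=8-K_Y^2\leq3$. Take $\Sigma$ to contain the images of all singular fibres of $X\to\PP^1$. Define $\kappa(u)$ as in Lemma \ref{lem:div}, using the singular fibres of $Y$.

Given a point $x=(u,y)$ to be counted, let $\fq$ be the product of the places that lie in $V_0$ or satisfy $G_v(x)>1$. Then $\N\fq\ll R$. Let $\fn$ be the part of $\fm(u)$ supported on $\fq$. If $v\mid\fq$ and $v\notin V_0$ then $m_v\geq1$, for otherwise $\Phi_v^X=\Phi_v^Y=1$.

Suppose first that $\N\fn\leq R^2$. At the places $v\mid\fq$ we apply Lemma \ref{lem:local} to $X$. At the other places we have $\Phi_v^X(x)=\Phi_v^Y(x)$, and we apply Lemma \ref{lem:local'} to $Y$. For fixed $\fq$ and $u$ this gives $O(R^\ve\kappa(u))$ elements $(g_v)$ such that
$$
\prod_v\Phi_v^X(x)\ll R^\ve\,\frac{\N\fn}{\N\fq}\max_{(g_v)}\prod_v\phi_{g_v}(y).
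$$
By Lemma \ref{lem:line}, the number of possible $y$ is
$$
\ll R^\ve\kappa(u)\Big(1+\frac{Z\N\fn}{T^2\N\fq}\Big).
$$
We sum over $u$ with $\fn\mid\fm(u)$ by Lemma \ref{lem:div}. For each $\fq$ there are $O(R^\ve)$ choices of $\fn$, by \eqref{eq:rankin}. The total is therefore
$$
\ll R^\ve(\log T)^r\sum_{\N\fq\ll R}\Big(T^2+\frac Z{\N\fq}\Big)\ll RT^{2+\ve}+R^\ve Z(\log T)^r .
$$

Suppose next that $\N\fn>R^2$. Since $q_v\ll R$ for all $v\mid\fq$, there is a divisor $\fn'\mid\fn$ with $R^2<\N\fn'\ll R^3$. This time we use only the inequality $H_Y(x)\leq RZ$, and apply Lemma \ref{lem:local'} at every place. For fixed $u$ the number of possible $y$ is $O(\kappa(u)(1+RZ/T^2))$. There are $O(R^{1+\ve})$ pairs $(\fq,\fn')$, and $R^3\leq T^{1/3}$. So Lemma \ref{lem:div} bounds the total by
$$
\ll R^{1+\ve}\cdot\frac{T^2(\log T)^r}{R^2}\Big(1+\frac{RZ}{T^2}\Big),
$$
which is also acceptable.
\end{proof}

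\begin{lemma}\label{lem:tail}
There exists $\delta>0$ such that, for all $B\geq2$ and $R_0\geq1$, we have
$$
\#\{x\in U(k):H_M(x)\leq B,\ G(x)>R_0\}\ll R_0^{-\delta}B(\log B)^{b-1}+B^{1-\delta}.
$$
\end{lemma}

\begin{proof}
We may assume that $X\neq Y$. Choose $\theta>0$ with $\theta\leq\min_j\nu_j$ and $n\theta\leq d(L)-4$. By \eqref{eq:d}, Lemma \ref{lem:convex} applies to $M-\theta\sum E_j$, and it yields surfaces $S_i$ lying between $X$ and $Y$. On $U$ we then have
\begin{equation}\label{eq:compare}
G^\theta\min_iH_{-K_{S_i}}\ll H_M,\qquad G^\theta H_{-K_X}\ll H_M,\qquad H_Y\ll GH_M .
\end{equation}
By the first of these and Lemma \ref{lem:linear}, the points with $G(x)>B^{1/100}$ contribute $O(B^{1-\theta/100+\ve})$.

We sort the remaining points into ranges $R/2<G(x)\leq R$, where $R$ is a power of $2$ with $R_0<R\leq2B^{1/100}$. Put $Z=CBR^{-\theta}$ for a large constant $C$. Then \eqref{eq:compare} gives
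$$
\min_iH_{-K_{S_i}}(x)\leq Z,\qquad H_{-K_X}(x)\leq Z,\qquad H_Y(x)\ll BR .
$$
It is enough to show that each range contributes
\begin{equation}\label{eq:goal}
\ll R^\ve Z(\log B)^{b-1}+B^{9/10}.
\end{equation}

Suppose first that $Y\not\cong\PP^2$. Then $Y$ has finitely many rulings, and for each $x\in U(k)$ one of them satisfies
$$
H(f(x))\ll H_Y(x)^{2/5}.
$$
Indeed, in degree $5$ the five fibre classes sum to $-2K_Y$, and in degree $6$ the three fibre classes sum to $-K_Y$. In degree $7$ and on $\PP^1\times\PP^1$ one has $-2K_Y\geq3(F_1+F_2)$, and on $\FF_1$ one has $-K_Y\geq3F$.

Fix such a ruling $f$. It is also a ruling of each $S_i$. By Lemma \ref{lem:fibres}, the points with $H(f(x))\leq R^9$ contribute $O(R^\ve(R^{18}+Z))$. For the others we apply Lemma \ref{lem:logfree}, with $T$ running over powers of $2$ such that $R^9<T\ll(BR)^{2/5}$. Since $r+1=b-1$, they contribute
$$
\ll R^\ve Z(\log B)^{b-1}+R(BR)^{4/5+\ve}.
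$$
This proves \eqref{eq:goal} in the present case.

Finally suppose that $Y=\PP^2$, so that $b=1$. The first blow-up gives a morphism $X\to\FF_1$, and we let $f$ be the ruling of $\FF_1$. Since $-K_Y=3F+3E_1$, we have
$$
H(f(x))^3\ll H_Y(x)\ll(RH(f(x)))^3 .
$$
Both $H_{-K_X}$ and $H_{-K_{S_i}}$ are $O(H_Y)$ on $U$. By Lemma \ref{lem:linear}, the points with $H(f(x))\leq R^9$ therefore contribute
$$
\ll\min\{Z,R^{30}\}^{1+\ve}\ll R^\ve Z .
$$
For the others we apply Lemma \ref{lem:logfree} to $X\to\FF_1$, for which the analogue of $G$ is at most $G$. Here $r=0$, and we may replace $Z$ by $\min\{Z,C(RT)^3\}$. Summing over powers of $2$ with $T\ll(BR)^{1/3}$, we obtain
$$
\ll R^\ve Z\log R+R(BR)^{2/3+\ve},
$$
because only $O(\log R)$ of these $T$ satisfy $C(RT)^3\geq Z$. This establishes \eqref{eq:goal}, and with it the lemma.
\end{proof}

\section{The main term}\label{s:main}

Let $N(B):=\#\{x\in U(k):H_M(x)\leq B\}$, so that $N_{U,L}(B)=N(B^a)$. We treat the two cases of Lemma \ref{lem:mmp} in turn.

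\subsection{Contraction to a del Pezzo surface}

We shall use the following known result. For toric surfaces the asymptotic formula is due to Batyrev and Tschinkel \cite{BT1}, and arbitrary metrics are covered by Santens \cite{S}, on taking the boundary divisor to be empty (see also \cite{CLT} and \cite{Huang}). For the quintic surface it is due to Bernert, Derenthal and Wilsch \cite{BDW}. One passes from smooth to continuous metrics by uniform approximation, and the accompanying equidistribution allows the open subset to be shrunk.

\begin{lemma}\label{lem:known}
Let $Y$ be a split del Pezzo surface of degree at least $5$, and let $U\subseteq Y$ be a sufficiently small dense open subset. Let $H'$ be the height attached to any continuous adelic metric on $-K_Y$, with Tamagawa measure $\tau_{H'}$. Then
$$
\#\{x\in U(k):H'(x)\leq B\}\sim\alpha(Y)\,\tau_{H'}(Y(\AA_k))\,B(\log B)^{\rank\Pic Y-1},
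$$
where $\alpha(Y)$ is the constant defined by Peyre \cite{P}.
\end{lemma}

In case (i) we have $M=-K_Y-\sum(1-\nu_j)E_j$. Thus $M$ is identified with $-K_Y$ away from the exceptional locus, and we let $\Gamma_v$ be the ratio of the two metrics there. Then
$$
H_M=H_Y\Big/\prod_v\Gamma_v,\qquad \Gamma_v\asymp\prod_jG_{j,v}^{1-\nu_j},
$$
with equality in the second relation for almost all $v$. Since every $\nu_j<1$, the function $\Gamma_v$ tends to infinity at the points of $Y$ that are blown up. Hence, for any $W\geq2$, the function
$$
\Gamma^{(W)}:=\prod_{q_v\leq W}\min\{\Gamma_v,W\}
$$
is positive and continuous on $Y(\AA_k)$. So $H_Y/\Gamma^{(W)}$ is an anticanonical height on $Y$, with Tamagawa measure $\Gamma^{(W)}\tau_{H_Y}$. If $N^{(W)}(B)$ denotes its counting function on $U$, Lemma \ref{lem:known} gives
$$
N^{(W)}(B)\sim c^{(W)}B(\log B)^{b-1},\qquad c^{(W)}:=\alpha(Y)\int_{Y(\AA_k)}\Gamma^{(W)}\d\tau_{H_Y}.
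$$

For large $W$ the functions $\Gamma^{(W)}$ increase to $\prod_v\Gamma_v$. Moreover there is a constant $C$ such that $\Gamma^{(W)}(x)=\prod_v\Gamma_v(x)$ whenever $G(x)\leq W/C$. Indeed, for such $x$ we have $\Gamma_v(x)\leq W$ for all $v$, and $G_v(x)=1$ if $q_v>W$. Lemma \ref{lem:tail} now implies that
$$
0\leq N(B)-N^{(W)}(B)\ll W^{-\delta}B(\log B)^{b-1}+B^{1-\delta}.
$$
In particular the numbers $c^{(W)}$ are bounded. We let $B\to\infty$ and then $W\to\infty$, using monotone convergence. On replacing $B$ by $B^a$ we arrive at \eqref{manin}, with
\begin{equation}\label{eq:c1}
c_{U,L}=a^{b-1}\alpha(Y)\int_{Y(\AA_k)}\prod_v\Gamma_v\d\tau_{H_Y}\in(0,\infty).
\end{equation}

The adjoint divisor $K_X+M$ is rigid, and the complement of its support has Picard group $\Pic Y$. On this complement, the local measures in \eqref{eq:c1} are the ones induced by the metric on $L$. Thus \eqref{eq:c1} is the constant prescribed in \cite{BT2}.

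\subsection{Contraction to a conic bundle}

In case (ii), let $f$ be the ruling of $X$ with fibre $F$. We may assume that $U$ avoids the singular fibres. By \eqref{eq:M}, the restriction of $H_M$ to a fibre $f^{-1}(u)\cong\PP^1$ that meets $U$ is an anticanonical height. By Schanuel's theorem, in the form given by Peyre \cite{P}, this fibre contributes $(c_u+o(1))B$ to $N(B)$, where $c_u>0$ is its Peyre constant.

Choose $\theta>0$ with $\theta<c$ and $2\theta\leq d(L)-4$. Lemma \ref{lem:convex} applies to $M-\theta F$, and gives
$$
H(f(x))^\theta\min_iH_{-K_{S_i}}(x)\ll H_M(x)
$$
on $U$, where $f$ is a ruling of each $S_i$. By Lemma \ref{lem:linear}, the points with $H(f(x))>B^{1/4}$ contribute $O(B^{1-\theta/4+\ve}+1)$ to $N(B)$. By Lemma \ref{lem:fibres}, those with $T/2<H(f(x))\leq T$ contribute $O(T^\ve(T^2+BT^{-\theta}))$. We sum this over powers of $2$ with $T_0<T\leq2B^{1/4}$. For each fixed $T_0\geq1$ we obtain
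$$
\frac{N(B)}B=\sum_{\substack{u\in f(U)(k)\\ H(u)\leq T_0}}c_u+O(T_0^{-\theta/2})+o(1)
$$
as $B\to\infty$. Letting $T_0\to\infty$, we see that the series converges and that \eqref{manin} holds with
$$
c_{U,L}=\sum_{u\in f(U)(k)}c_u .
$$
This is the prediction of \cite{BT2} when the adjoint class defines a fibration. The proof of the theorem is complete.

\section{Del Pezzo surfaces}\label{s:dp}

It remains to prove the corollary. If $K_X^2=4$ and $L$ is not proportional to $-K_X$, then $K_X+a(L)L$ is effective and non-zero, so $d(L)>4$.

Now let $X$ be the blow-up of $\PP^2$ in $s\in\{6,7,8\}$ points in general position. The Weyl group acts on the nef cone. A fundamental domain consists of the classes $e\Lambda-\sum m_jE_j$ with
$$
m_1\geq\dots\geq m_s\geq0,\qquad e\geq m_1+m_2+m_3 .
$$
This is the simplicial cone generated by the basis
\begin{equation}\label{eq:rays}
\Lambda,\quad\Lambda-E_1,\quad2\Lambda-E_1-E_2,\quad3\Lambda-E_1-\dots-E_j\quad(3\leq j\leq s)
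\end{equation}
of $\Pic X$. We normalise volumes so that the simplicial cone generated by $D_0,\dots,D_s$ has volume
$$
\frac{|\det(D_0,\dots,D_s)|}{\prod_i(-K_X\cdot D_i)}.
$$

\subsection{Cubic surfaces}

When $s=6$, the nef cone has volume
$$
\frac{51840}{3\cdot2\cdot4\cdot6\cdot5\cdot4\cdot3}=6 .
$$
Scale $L$ so that $-K_X\cdot L=4$. Then $d(L)\leq4$ if and only if $K_X+L$ is effective. This class has anticanonical degree $1$, so it is effective precisely when it lies in the convex hull of the $27$ lines $\ell$. Hence the ample classes not covered by the theorem are those in the cone generated by the $27$ nef classes $-K_X+\ell$.

The convex hull of the lines has $72$ facets that are simplices, each spanned by six skew lines. Its other $27$ facets are cross-polytopes, each spanned by the ten lines in the fibres of a ruling. Each cross-polytope splits into $16$ simplices sharing a diagonal. The vertices of a simplex of the first kind generate the lattice $\Lambda^\perp$, for a suitable choice of $\Lambda$. Those of the second kind generate $F^\perp$. Together with $-K_X$ they have determinant $\pm3$ and $\pm2$, respectively.

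Subdividing from the ray through $-K_X$, we find that the excluded cone has volume
$$
\frac{72\cdot3+27\cdot16\cdot2}{3\cdot4^6}=\frac{45}{512}.
$$
This is $15/1024$ of the nef cone, as required.

\subsection{Degrees two and one}

Let $F=\Lambda-E_1$. Since $F$ is nef we have $a(L)\,F\cdot L\geq2$. Therefore $d(L)>4$ whenever
$$
\psi(L):=\frac{2F\cdot L}{-K_X\cdot L}-1<0 .
$$
The values $\psi_0,\dots,\psi_s$ of $\psi$ at the classes \eqref{eq:rays} are the first $s+1$ terms of the sequence
$$
-\tfrac13,\ -1,\ -\tfrac12,\ -\tfrac13,\ -\tfrac15,\ 0,\ \tfrac13,\ 1,\ 3 .
$$
On a simplex, an affine function with these values at the vertices is non-negative on a proportion
$$
\sum_{\psi_j>0}\ \prod_{i\neq j}\frac{\psi_j}{\psi_j-\psi_i}
$$
of the volume. For $s=7$ and $s=8$ this equals
$$
\frac{15}{64}-\frac1{128}=\frac{29}{128}<0.23,\qquad
\frac{59049}{71680}-\frac{15}{128}+\frac1{1024}=\frac{50719}{71680}<0.71,
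$$
respectively. Since $d(L)$ is invariant under the Weyl group, the corollary follows.

\end{document}
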